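\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hR}{h^{\mathrm{Rok}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\e}{\mathbf{e}}

\title{\textbf{Entropy of the Ising Model on Free Groups\\ at Every Temperature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-1.4cm}
\begin{center}
\begin{minipage}{0.8\textwidth}
We study the problem of computing the entropy of a Markov chain indexed by a free group. In ``Optimal recovery of block models with $q$ communities'' \cite{CS}, Chin and Sly trap a quantity on a large graph between two problems on a tree, one with exact labels and one with noisy labels, and then prove that the noise makes no difference. We apply this principle in ergodic theory. For the Ising chain on a free group, at every temperature, we prove that sofic entropy takes exactly one finite value as the sofic approximation varies, that this value is the Rokhlin entropy, and that it is given by a formula in the belief propagation fixed point. The same holds for all Markov chains with positive transition matrices close to the identity. We also identify the largest zero entropy factor of the Ising chain, and deduce that the chain has completely positive entropy exactly when $\lambda^2d\le1$.
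\end{minipage}
\end{center}

\section{Introduction}
\subsection{Background}
The entropy rate of a stationary process on $\mathbb Z$ can be described in two ways. It is the growth rate of the number of typical words, and it is the least Shannon entropy per symbol with which the process can be recoded. On a non-amenable group these descriptions lead to two separate invariants. The first is Bowen's \emph{sofic entropy} \cite{BowenSofic}. One chooses finite graphs that look locally like the group, called a sofic approximation, and counts the labelings that look locally like the process. If there are none, the entropy is $-\infty$. The second is \emph{Rokhlin entropy}, the infimum of the Shannon entropies of generating partitions. Two basic questions of the subject are whether different approximations can give different finite values, and whether for a free action a finite value must equal the Rokhlin entropy. We refer to the survey \cite{BowenSurvey} for both. For topological systems, different positive values do occur \cite{ABL}, and the example comes from the low temperature phase of a spin system on a tree.

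After i.i.d.\ processes, the standard test case is the Ising chain on a free group. This is the broadcast process with correlation $\lambda$ on a tree in which every vertex has $d+1$ neighbors. Seward \cite{SewardWeak} gave a general upper bound on Rokhlin entropy. Alpeev \cite{Alpeev} and Austin and Podder \cite{AP} showed that it is attained under hypotheses that require the Gibbs measure to be unique, which for the Ising chain means $|\lambda|d\le1$. For uniformly random approximations, Shriver \cite{ShriverTypical} showed that the typical sofic entropy is Bowen's $f$-invariant below the Kesten--Stigum threshold $\lambda^2d=1$, and is $-\infty$ above it. At low temperature the $f$-invariant is negative, so it cannot be the answer there. To our knowledge, both questions were open for the Ising chain outside the uniqueness regime, and above the threshold the value of the Rokhlin entropy was unknown. We answer both questions for this chain and find the value. We do not answer them for arbitrary actions.

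Our approach comes from community detection. Mossel, Neeman and Sly \cite{MNS} for two communities, and Chin and Sly \cite{CS} for $q$ communities, found the optimal accuracy in the sparse block model in three steps. A majority estimate shows that the root of a tree can be guessed well even from noisy labels. This is used to prove that the posteriors from noisy and exact labels merge. A coupling then places the problem on the graph between the two problems on the tree. Abbe, Cornacchia, Gu and Polyanskiy \cite{ACGP} used the same scheme for the conditional entropy of the block model, and Yu and Polyanskiy \cite{YP} proved the tree statement for two labels at every temperature. In all of this work the graph is random and comes with a Gibbs posterior. A sofic approximation is an arbitrary sequence of graphs, and all we know is that each carries one suitable labeling. Our main new step is to show that the tree problem with exact labels still gives a lower bound.

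\subsection{Main Definitions}
Let $\Gamma$ be the free group on $s_1,\dots,s_r$ with $r\ge2$. Put $S=\{s_1^{\pm1},\dots,s_r^{\pm1}\}$ and $d=2r-1$. We view $\Gamma$ as a tree rooted at the identity $e$, with edges $\{g,gs\}$. Write $L_R$ and $B_R$ for the sphere and ball of radius $R$ about $e$. For $s\in S$, let $T_s$ be the set of reduced words beginning with $s$, which is a $d$-ary tree with root $s$. We write $H$ and $I$ for Shannon entropy and mutual information, $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ for the corresponding operator norm.

A \emph{Markov chain} is specified by a distribution $\pi$ on $[q]$ and stochastic matrices $(M_s)_{s\in S}$ such that
\[ \pi(a)M_s(a,b)=\pi(b)M_{s^{-1}}(b,a). \]
Throughout, all entries are assumed to be positive. We draw $\sigma_e$ from $\pi$, and for each child $gs$ of $g$ we draw $\sigma_{gs}$ from $M_s(\sigma_g,\cdot)$. The law $\mu$ of $\sigma$ is invariant under the shift $(g\sigma)_h=\sigma_{g^{-1}h}$. The \emph{Ising chain} with parameter $\lambda\in(-1,1)$ has labels $\pm1$, uniform $\pi$, and $M_s(a,b)=(1+\lambda ab)/2$. The tail $\sigma$-algebra $\T$ consists of the events that, for every $R$, depend only on the labels outside $B_R$. We identify events that differ by a null set.

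Correlations decay with distance, so every $g\ne e$ acts as a mixing transformation. In a nontrivial factor, the fixed set of $g$ is therefore null or conull, and it cannot be conull. Thus $\mu$ and all of its nontrivial factors are ergodic and essentially free.

The Rokhlin entropy $\hR$ of an ergodic action is the infimum of $H(\beta)$ over countable measurable partitions $\beta$ whose translates generate all events. A \emph{sofic approximation} $\Sigma$ is a sequence of right actions of $\Gamma$ on finite sets $V_n$, in which each $g\neq e$ fixes a vanishing fraction of the points. (For a free group nothing is lost by using genuine actions.) We regard $V_n$ as a graph with edges $\{v,vs_i\}$. For $x\in[q]^{V_n}$ define
\[ x^v=(x_{vg})_{g\in\Gamma},\qquad P_x=\frac1{|V_n|}\sum_{v\in V_n}\delta_{x^v}. \]
Let $\Omega_n(m,\eta)$ be the set of $x$ for which the marginals of $P_x$ and $\mu$ on $B_m$ are at total variation distance less than $\eta$. Such $x$ are called \emph{good models}, and the sofic entropy is
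\[ h_\Sigma(\mu)=\inf_{m,\eta}\ \limsup_{n\to\infty}\frac1{|V_n|}\log|\Omega_n(m,\eta)|. \]

Finally we introduce noisy labels. Let $(U_g)$ be i.i.d.\ uniform on $[0,1]$ and independent of $\sigma$. Set $\tau^t_g=\sigma_g$ if $U_g<t$, and $\tau^t_g=*$ otherwise. The two tree quantities that we compare are
\[ \psi(t)=\lim_{R\to\infty}H\big(\sigma_e\mid\tau^t_{\Gamma\setminus e},\sigma_{L_R}\big),\qquad \tilde\psi(t)=H\big(\sigma_e\mid\tau^t_{\Gamma\setminus e}\big). \]
The limit is increasing, by the Markov property. The definition of $\tilde\psi$ makes sense for any process with finitely many labels.

\subsection{Main Results}
\begin{lemma}\label{lower}
For every Markov chain $\mu$ and every sofic approximation $\Sigma$ with $h_\Sigma(\mu)\ne-\infty$,
\[ h_\Sigma(\mu)\ge\int_0^1\psi(t)\,dt. \]
\end{lemma}

\begin{lemma}[Bowen \cite{BowenSofic}, Seward \cite{SewardWeak}]\label{upper}
Let $\mu$ be an ergodic, essentially free, shift-invariant process with finitely many labels on a countably infinite group. Then for every sofic approximation $\Sigma$,
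\[ h_\Sigma(\mu)\le\hR(\mu)\le\int_0^1\tilde\psi(t)\,dt. \]
\end{lemma}

We prove the first lemma and quote the second. The integral in the second is called percolative entropy in \cite{AP}. Together they place both invariants between an exact and a noisy problem on the tree. Showing that the two ends agree, and evaluating them, gives our main theorem.

\begin{thm}\label{main}
Let $\mu$ be the Ising chain with any $\lambda\in(-1,1)$, or any Markov chain with $\|M_s-I\|\le10^{-5}$ for all $s\in S$. There exist sofic approximations with $h_\Sigma(\mu)\ne-\infty$, and for every one of them
\begin{equation}\label{formula}
h_\Sigma(\mu)=\hR(\mu)=H(\sigma_e\mid\T)-\sum_{i=1}^rI(\sigma_e;\sigma_{s_i}\mid\T).
\end{equation}
\end{thm}

For the Ising chain, $\T$ is trivial if and only if $\lambda^2d\le1$ \cite{KS,BRZ}. In that range \eqref{formula} equals
\[ (1-r)\log2+rH\Big(\frac{1+\lambda}2,\frac{1-\lambda}2\Big), \]
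which is the $f$-invariant \cite{BowenMarkov}. Above the threshold, the conditional laws in \eqref{formula} are obtained by Bayes' rule from the nontrivial fixed point of belief propagation. The next theorem explains why the tail appears.

\begin{thm}\label{pinsker}
For the Ising chain, the factor defined by $\T$ has Rokhlin entropy zero, and it contains every factor of Rokhlin entropy zero. Consequently, all nontrivial factors have positive Rokhlin entropy if and only if $\lambda^2d\le1$.
\end{thm}

The closest earlier result here is the spectral theorem of \cite{SewardKoopman}. Above the threshold it yields some nontrivial factor with zero \emph{outer} entropy, which is a weaker property, and it does not identify that factor.

Sections \ref{secMaj} and \ref{secCompare} compare noisy and exact labels on the tree, first at low temperature and then for the Ising chain in general. Section \ref{secInt} evaluates the integral. Section \ref{secCount} proves Lemma \ref{lower} and Theorem \ref{main}, and ends with an application to other groups. Section \ref{secPinsker} proves Theorem \ref{pinsker}.

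\section{Weighted Majority Method}\label{secMaj}
In this section we assume that $\|M_s-I\|\le\epsilon=10^{-5}$ for all $s$, and we fix $t\in(0,1]$. The aim is to guess the labels along a path from $\tau^t$, with an error bound that does not deteriorate as $t\to0$. As in \cite{MNS,CS}, we start from the mean and variance of a linear statistic of Kesten--Stigum type. We then take a majority over side branches of the path.

\subsection{Mean and Variance}
\begin{defn}
Let $\e_a$ be the $a$th standard row vector. For $u\ne e$ set
\[ Z_{u,0}=t^{-1}\mathbf 1(U_u<t)\,\e_{\sigma_u},\qquad Z_{u,k+1}=\frac1d\sum_{us\text{ child of }u}Z_{us,k}M_s^{-1}. \]
The \emph{vote} of the child $us$ is the index of a largest coordinate of $Z_{us,k}M_s^{-1}$. It is a function of the noisy labels in the subtree rooted at $us$.
\end{defn}

\begin{lemma}\label{vote}
For $k$ large enough in terms of $t$, and conditionally on any value of $\sigma_u$, the vote of each child of $u$ differs from $\sigma_u$ with probability at most $18\epsilon$.
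\end{lemma}
\begin{proof}
By induction $\E[Z_{u,k}\mid\sigma_u]=\e_{\sigma_u}$. Let $v_k$ be the supremum over $u$ and $a$ of $\E[|Z_{u,k}-\e_a|^2\mid\sigma_u=a]$, so that $v_0\le1/t$. Since $M_s(a,a)\ge1-\epsilon$,
\[ \E\big[|\e_{\sigma_{us}}-\e_aM_s|^2\mid\sigma_u=a\big]=1-\sum_bM_s(a,b)^2\le2\epsilon. \]
Also $\|M_s^{-1}\|^2\le(1-\epsilon)^{-2}\le3/2$. Decomposing the variance according to $\sigma_{us}$ gives
\begin{equation}\label{onechild}
\E\big[|Z_{us,k}M_s^{-1}-\e_a|^2\mid\sigma_u=a\big]\le\tfrac32(v_k+2\epsilon).
\end{equation}
The $d\ge3$ children contribute independently given $\sigma_u$, so $v_{k+1}\le v_k/2+\epsilon$. Hence $v_k\le4\epsilon$ for large $k$, and \eqref{onechild} is then at most $9\epsilon$. A wrong vote requires the squared distance in \eqref{onechild} to be at least $1/2$, so Markov's inequality finishes the proof.
\end{proof}

\subsection{Majority Along a Path}
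\begin{prop}\label{path}
Let $u_1,\dots,u_{m+1}$ be a path directed away from the root, with $u_1\ne e$. There are guesses for $\sigma_{u_1},\dots,\sigma_{u_m}$, depending only on the noisy labels below $u_1$, such that
\[ \Prob(\text{at least $m/2$ guesses are wrong})\le(2d)^{-m}. \]
\end{prop}
\begin{proof}
At $u_j$ take the most common vote among the $d-1$ children other than $u_{j+1}$. If this guess is wrong, then at least half of the votes are wrong. Given the labels on the path, all of the votes are independent. By Lemma \ref{vote}, the guesses are then independent and each is wrong with probability at most
\[ 2^{d-1}(18\epsilon)^{(d-1)/2}\le12^{-(d-1)}\le(4d)^{-2}. \]
A union bound over subsets of the path gives $2^m(4d)^{-m}$.
\end{proof}

\section{Comparison of Noisy and Exact Estimates}\label{secCompare}
We now show that distant exact labels add nothing to the noisy ones. We first express this property through posterior vectors on a single branch. We then derive it at low temperature from the majority estimate, and finally for the Ising chain at every temperature.

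\subsection{The Posterior Vectors}
For $s\in S$ and $R\ge1$ define
\[ X_s^{(R)}=\Prob\big(\sigma_s=\cdot\mid\tau^t_{T_s},\sigma_{T_s\setminus B_{R-1}}\big),\qquad W_s=\Prob\big(\sigma_s=\cdot\mid\tau^t_{T_s}\big). \]
By the Markov property, $X_s^{(R)}$ depends only on the noisy labels in $B_{R-1}$ and the exact labels on $L_R$. Since $W_s$ is a conditional expectation of $X_s^{(R)}$, we have a version of the identity used in \cite[Section 7.2]{CS},
\begin{equation}\label{pyth}
\E|X_s^{(R)}-W_s|^2=\E|X_s^{(R)}|^2-\E|W_s|^2.
\end{equation}

\begin{defn}
A chain is \emph{robust} if \eqref{pyth} tends to $0$ as $R\to\infty$, for every $s\in S$ and $t\in(0,1]$.
\end{defn}
This property is called boundary irrelevance in \cite{ACGP}.

\begin{lemma}\label{consequences}
A robust chain has the following properties.
\begin{enumerate}
\item[(a)] $\psi(t)=\tilde\psi(t)$ for all $t\in(0,1]$.
\item[(b)] For $\Lambda=\{e\}$ and $\Lambda=\{e,s\}$ we have $\lim_{t\downarrow0}H(\sigma_\Lambda\mid\tau^t)=H(\sigma_\Lambda\mid\T)$.
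\item[(c)] The function $w_s(t)=\E|W_s|^2$ is nondecreasing and continuous on $(0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Bayes' rule gives
\[ \Prob\big(\sigma_e=a\mid\tau^t_{\Gamma\setminus e},\sigma_{L_R}\big)\ \propto\ \pi(a)\prod_{s\in S}\sum_b\frac{M_s(a,b)X_s^{(R)}(b)}{\pi(b)}, \]
and the posterior without $\sigma_{L_R}$ is the same expression in the $W_s$. All factors are bounded away from zero, so the posterior is a continuous function of these vectors. This proves (a).

In the same way, the posterior of $\sigma_\Lambda$ is, for each value of $\tau^t_\Lambda$, a continuous function of the vectors of the subtrees hanging from $\Lambda$. These subtrees are translates of the branches $T_{s'}$. Hence $H(\sigma_\Lambda\mid\tau^t)=\sup_RH(\sigma_\Lambda\mid\tau^t,\sigma_{L_R})$ for $t>0$. For fixed $R$, the entropy on the right is a nonincreasing polynomial in $t$. Taking the supremum over $t>0$ and exchanging the two suprema gives $\sup_RH(\sigma_\Lambda\mid\sigma_{L_R})$, which is $H(\sigma_\Lambda\mid\T)$ by backward martingale convergence. This proves (b).

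Monotonicity in (c) is Jensen's inequality. By martingale convergence and robustness,
\[ w_s(t)=\sup_R\E\big|\Prob(\sigma_s=\cdot\mid\tau^t_{T_s\cap B_R})\big|^2=\inf_R\E|X_s^{(R)}|^2. \]
So $w_s$ is both a supremum and an infimum of polynomials in $t$, and is therefore continuous.
\end{proof}

\subsection{Contraction at Low Temperature}
In \cite{CS}, the majority estimate is turned into a contraction by bounding the gradient of the Bayesian recursion. We use the disagreement argument of van den Berg \cite{vdB} instead, which gives constants that are independent of $q$.

Let $\sigma'$ be a second labeling of $T_s$, drawn from the conditional law of $\sigma_{T_s}$ given $\tau^t_{T_s}$ and conditionally independent of $\sigma$. Let $\mathcal D_R$ be the event that $\sigma$ and $\sigma'$ differ at every vertex of some path from $s$ to $L_R$.

\begin{lemma}\label{swap}
For every chain, $\E|X_s^{(R)}-W_s|^2\le\Prob(\mathcal D_R)$.
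\end{lemma}
\begin{proof}
Let $\mathcal H$ be generated by $\tau^t_{T_s}$ and by both labelings on $T_s\setminus B_{R-1}$. Given $\mathcal H$, the label $\sigma_s$ has law $X=X_s^{(R)}$, and $\sigma'_s$ has the law $X'$ computed in the same way from $\sigma'$.

On the complement of $\mathcal D_R$, exchange $\sigma$ and $\sigma'$ on the component of $s$ in the set where they differ. This component, which may be empty, lies in $B_{R-1}$ and contains no revealed label. The two labelings agree on its outer boundary. The conditional probability of the pair is a product of vertex and edge weights, so the exchange preserves it. We have thus found a measure-preserving involution of $\mathcal D_R^c$ that interchanges $\sigma_s$ and $\sigma'_s$. It follows that
\[ |X-X'|^2\le\sum_a|X(a)-X'(a)|\le2\,\Prob(\mathcal D_R\mid\mathcal H). \]
Given $\tau^t_{T_s}$, the vectors $X$ and $X'$ are i.i.d.\ with mean $W_s$, so $\E|X-X'|^2=2\,\E|X-W_s|^2$.
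\end{proof}

\begin{prop}\label{lowtemp}
If $\|M_s-I\|\le10^{-5}$ for all $s$, then $\E|X_s^{(R)}-W_s|^2\le2^{2-R}$ for all $t\in(0,1]$. In particular the chain is robust.
\end{prop}
\begin{proof}
Fix one of the $d^{R-1}$ paths from $s$ to $L_R$ in $T_s$, and form the guesses of Proposition \ref{path} with $m=R-1$. If $\sigma$ and $\sigma'$ differ along the whole path, then at least half of the guesses are wrong for one of the two labelings. The guesses depend only on $\tau^t_{T_s}$, and $(\sigma',\tau^t_{T_s})$ has the same law as $(\sigma_{T_s},\tau^t_{T_s})$. Therefore $\Prob(\mathcal D_R)\le2d^{R-1}(2d)^{-(R-1)}$, and we apply Lemma \ref{swap}.
\end{proof}

\subsection{From Low Temperature to Every Temperature}
For two labels we use the following black box. A channel with input $\pm1$ is \emph{symmetric} if some involution of its outputs interchanges the two output laws, and \emph{nontrivial} if these laws differ.

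\begin{thm}[Yu and Polyanskiy {\cite[Theorem 1]{YP}}]\label{YP}
Consider the Ising broadcast process on the $d$-ary tree, $d\ge2$. Observe each label above depth $k$ through a fixed symmetric channel, which may be trivial, and each label at depth $k$ through a fixed nontrivial symmetric channel. The observations are independent given the labels. As $k\to\infty$, the law of the posterior of the root converges weakly, and the limit does not depend on the channel used at depth $k$.
\end{thm}

\begin{prop}\label{ising}
The Ising chain is robust for every $\lambda\in(-1,1)$.
\end{prop}
\begin{proof}
Apply Theorem \ref{YP} on $T_s$, with the channel $\sigma_g\mapsto\tau^t_g$ above the last level. If the last level is observed exactly, the posterior is $X_s^{(R)}$. If it is observed through $\tau^t$ as well, the posterior converges almost surely to $W_s$. Hence $\E|X_s^{(R)}|^2\to\E|W_s|^2$, and \eqref{pyth} tends to zero.
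\end{proof}

\section{Evaluating the Integral}\label{secInt}
In this section we show that for a robust chain the integral of $\tilde\psi$ is the right side of \eqref{formula}. Define
\[ \Phi(t)=H(\sigma_e\mid\tau^t)-\sum_{i=1}^rI(\sigma_e;\sigma_{s_i}\mid\tau^t). \]
When $t$ increases, we learn more at $e$ and also in each branch. We will see that the first order effects of the branches cancel. This is a form of the familiar stationarity of the Bethe functional at a fixed point of belief propagation. We then show that the remaining terms are of second order.

\subsection{First Order Cancellation}
Let $D_s^t$ denote the data $(U_g,\tau^t_g)$ for $g\in T_s$, and let $O_s^t$ denote the same data for $g\notin T_s$. Including the $U_g$ does not change any posterior, and it makes the data at time $t$ a function of the data at any later time. Since $\Gamma\setminus T_s=sT_{s^{-1}}$, a shift carries $(O_s,\sigma_e,\sigma_s,D_s)$ to $(D_{s^{-1}},\sigma_{s^{-1}},\sigma_e,O_{s^{-1}})$. For $t<t'$ set
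\[ c_s=I\big(O_s^{t'};D_s^{t'}\mid O_s^t,D_s^t\big), \]
so that $c_s=c_{s^{-1}}$.

\begin{lemma}\label{first}
For every chain and $0<t<t'\le1$,
\[ \big|\Phi(t')-\Phi(t)+(t'-t)\tilde\psi(t)\big|\le\sum_{i=1}^rc_{s_i}. \]
\end{lemma}
\begin{proof}
The variables $O_s^t,\sigma_e,\sigma_s,D_s^t$ form a Markov chain in this order. Expanding $I(\sigma_e;\sigma_s)=I(O_s^t,\sigma_e;\sigma_s,D_s^t)$ by the chain rule gives
\[ I(\sigma_e;\sigma_s\mid\tau^t)=I(\sigma_e;\sigma_s)-I(O_s^t;\sigma_s)-I(\sigma_e;D_s^t)+I(O_s^t;D_s^t). \]
Up to a constant independent of $t$, we therefore have
\begin{equation}\label{bethe}
\Phi(t)=\Big[H(\sigma_e\mid\tau^t)+\sum_{s\in S}I(\sigma_e;D_s^t)\Big]-\sum_{i=1}^rI(O_{s_i}^t;D_{s_i}^t).
\end{equation}
Put $b_s=I(O_s^t;D_s^{t'}\mid D_s^t)$. By the chain rule and the shift above, passing from $t$ to $t'$ increases $I(O_s;D_s)$ by $b_s+b_{s^{-1}}+c_s$.

In the bracket we pass from $t$ to $t'$ first at the vertex $e$, and then in one branch at a time. Since $H(\sigma_e\mid\tau^t)=(1-t)\tilde\psi(t)$, the first step contributes $-(t'-t)\tilde\psi(t)$. At the step for $T_s$, let $O$ be the current data outside $T_s$. It is independent of $D_s^{t'}$ given $\sigma_e$, so this step contributes
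\[ I(\sigma_e;D_s^{t'}\mid D_s^t)-I(\sigma_e;D_s^{t'}\mid D_s^t,O)=I(O;D_s^{t'}\mid D_s^t). \]
Now $O$ determines $O_s^t$ and is determined by $O_s^{t'}$, so this quantity lies in $[b_s,b_s+c_s]$. The terms $b_s$ cancel in \eqref{bethe}, and each generator leaves an error in $[-c_{s_i},c_{s_i}]$.
\end{proof}

\subsection{Second Order Terms}
\begin{lemma}\label{second}
There is a constant $C$, depending only on the chain, such that
\[ c_s\le C\big(w_s(t')-w_s(t)\big)\big(w_{s^{-1}}(t')-w_{s^{-1}}(t)\big). \]
\end{lemma}
\begin{proof}
Let $y,y'$ be the posteriors of $\sigma_e$ given $O_s^t$ and $O_s^{t'}$. Let $z,z'$ be the posteriors of $\sigma_s$ given $D_s^t$ and $D_s^{t'}$. The joint law of $(O_s^t,D_s^t)$ has density
\[ J(y,z)=\sum_{a,b}y(a)z(b)M_s(a,b)/\pi(b) \]
with respect to the product of its marginals, and likewise for the other three choices of times. The function $J$ is bounded away from zero on pairs of probability vectors, so $F=J\log J$ has bounded derivatives of each order there. The chain rule gives
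\[ c_s=\E\big[F(y',z')-F(y',z)-F(y,z')+F(y,z)\big], \]
where $(y,y')$ and $(z,z')$ are now taken to be independent.

Apply Taylor's formula with second order integral remainder in the first argument, and then in the second. The linear terms have mean zero, because $\E[y'\mid y]=y$ and $\E[z'\mid z]=z$. What remains is at most $C\,\E|y'-y|^2\,\E|z'-z|^2$. These two expectations are the increments of $w_{s^{-1}}$ and $w_s$.
\end{proof}

\begin{prop}\label{integral}
For a robust chain,
\[ \int_0^1\tilde\psi(t)\,dt=H(\sigma_e\mid\T)-\sum_{i=1}^rI(\sigma_e;\sigma_{s_i}\mid\T). \]
\end{prop}
\begin{proof}
Fix $t_0>0$ and sum Lemma \ref{first} over a partition of $[t_0,1]$. Each $w_s$ is monotone with values in $[0,1]$. By Lemma \ref{second}, the total error is therefore at most $Cr$ times the largest increment of any $w_s$. This tends to zero with the mesh, by Lemma \ref{consequences}(c). Since $\tilde\psi$ is monotone and $\Phi(1)=0$, we obtain $\Phi(t_0)=\int_{t_0}^1\tilde\psi(t)\,dt$. Now let $t_0\downarrow0$. We have
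\[ \Phi(t)=(1-2r)H(\sigma_e\mid\tau^t)+\sum_{i=1}^rH(\sigma_e,\sigma_{s_i}\mid\tau^t), \]
so Lemma \ref{consequences}(b) identifies the limit.
\end{proof}

\section{Counting Good Models}\label{secCount}
We now move from the tree to finite graphs. In this section $\mu$ is any Markov chain. To prove Lemma \ref{lower} we must produce many good models from a single one. The Gibbs measure of the graph is not directly useful, since at low temperature it may look nothing like $\mu$. Instead we start at the given model and resample small balls for a linear number of steps. This is short enough that the labeling remains a good model, and long enough that its conditional laws on balls become almost those of $\mu$. The second point is Holley's free energy argument \cite{Holley}, which Shriver \cite{ShriverGlauber} adapted to sofic approximations. We combine it with the chain rule in a random order, as used in \cite{Alpeev,AP,ACGP}.

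Call $v\in V_n$ \emph{$\rho$-regular} if $g\mapsto vg$ is injective on $B_\rho$. A sequence of actions is a sofic approximation exactly when, for each $\rho$, the fraction of $\rho$-regular points tends to $1$.

\subsection{Existence of Good Models}
The following two facts are standard.

\begin{lemma}\label{ergodic}
If $P_n$ are random shift-invariant measures and $\E P_n\to\mu$ weakly, then $P_n\to\mu$ in probability.
\end{lemma}
\begin{proof}
Any subsequential limit of the laws of $P_n$ is a distribution on invariant measures with mean $\mu$. Since $\mu$ is ergodic, this distribution is the point mass at $\mu$.
\end{proof}

\begin{lemma}\label{exists}
There are a sofic approximation and labelings $x_n\in[q]^{V_n}$ such that $P_{x_n}\to\mu$.
\end{lemma}
\begin{proof}
Take $x\in[q]^n$ with $N(a)=n\pi(a)+O(1)$ entries equal to $a$. For each $i$ choose integers $N_i(a,b)=n\pi(a)M_{s_i}(a,b)+O(1)$ whose row sums and column sums are the numbers $N(a)$. To do so, round the entries with $a,b<q$ and let the sums determine the rest. All entries are positive for large $n$. Let the $s_i$ act by independent permutations, each uniform subject to having exactly $N_i(a,b)$ points $v$ with $(x_v,x_{vs_i})=(a,b)$.

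Expose a ball of fixed radius about a uniform point, one edge at a time. A new edge in direction $s$ from a point labeled $a$ ends at a point labeled $b$ with probability $M_s(a,b)+o(1)$, and it ends at a point already seen with probability $o(1)$. So the expected fraction of $\rho$-regular points tends to $1$, and $\E P_x\to\mu$. By Lemma \ref{ergodic} we may choose realizations with the required properties.
\end{proof}

\subsection{Coupling the Tree with a Sofic Approximation}
Let $\Sigma$ be any sofic approximation with $h_\Sigma(\mu)\ne-\infty$. Each $\Omega_n(m,\eta)$ is nonempty for infinitely many $n$, so along a subsequence there are labelings $x_n$ with $P_{x_n}\to\mu$. We work along this subsequence, and write $V=V_n$, $N=|V|$ and $x=x_n$. Define the Gibbs measure
\[ \gamma(y)\ \propto\ \prod_{v\in V}\pi(y_v)\prod_{v\in V}\prod_{i=1}^r\frac{M_{s_i}(y_v,y_{vs_i})}{\pi(y_{vs_i})},\qquad y\in[q]^V. \]
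Fix positive integers $R$ and $K$, and let $\Lambda_v=vB_{R-1}$. An \emph{update at $v$} resamples the labels on $\Lambda_v$ from their conditional law under $\gamma$ given all other labels. If $v$ is $R$-regular, this is the law under $\mu$ of the labels on $B_{R-1}$ given those on $L_R$. Let $\nu_j$ be the law of the labeling obtained from $x$ by $j$ updates at independent uniform centers.

\begin{lemma}\label{stays}
If $j=j(n)\le KN$ and $Y\sim\nu_j$, then $P_Y\to\mu$ in probability.
\end{lemma}
\begin{proof}
Fix $m$ and $v$, and read the list of centers backward in time, starting with the set $A=vB_m$. When a center $u$ has $\Lambda_u\cap A\ne\emptyset$, call that step relevant and add $uB_R$ to $A$. Given the list, omitting steps that are not relevant does not change the law of $Y$ on $vB_m$. A step is relevant with conditional probability at most $|A||B_R|/N$, so the final set satisfies
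\[ \E|A|\le|B_m|\big(1+|B_R|^2/N\big)^{KN}\le|B_m|e^{K|B_R|^2}=:C. \]
The set $A$ is connected and contains $v$. Hence $A\subseteq vB_\rho$ with probability at least $1-C/\rho$. At a cost of $C/\rho$ in total variation, we may therefore perform only the updates with centers in $vB_\rho$, where we take $\rho\ge m$.

Suppose that $v$ is $(\rho+R)$-regular. Then these updates act on the restriction of $x^v$ to $B_{\rho+R}$ just as they would on the tree. Their centers, read as elements of $B_\rho$, have a law that does not depend on $v$. So they define a single Markov kernel on $[q]^{B_{\rho+R}}$, and this kernel preserves the marginal of $\mu$. We now average over $v$ and use $P_x\to\mu$. The marginals of $\E P_Y$ and $\mu$ on $B_m$ are then within $C/\rho+o(1)$. Since $\rho$ and $m$ are arbitrary, $\E P_Y\to\mu$, and Lemma \ref{ergodic} applies.
\end{proof}

\subsection{Entropy of the Resampled Model}
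For a measure $\nu$ on $[q]^V$, write $\nu^{v,y}$ for the conditional law of the labels on $\Lambda_v$ given that the other labels agree with $y$.

\begin{lemma}\label{equil}
There are a constant $C_0$, depending only on the chain, and a time $j<KN$ such that
\[ \frac1N\sum_{v\in V}\E_{Y\sim\nu_j}\big\|\nu_j^{v,Y}-\gamma^{v,Y}\big\|_{\mathrm{TV}}\le\sqrt{C_0/K}. \]
\end{lemma}
\begin{proof}
The factors in $\gamma$ are bounded above and below, so $\KL(\nu_0\|\gamma)=-\log\gamma(x)\le C_0N$. By the chain rule, an update at $v$ lowers $\KL(\nu_j\|\gamma)$ by exactly $\E\,\KL(\nu_j^{v,Y}\|\gamma^{v,Y})$. Relative entropy is convex, so averaging over the center gives
\[ \KL(\nu_{j+1}\|\gamma)\le\KL(\nu_j\|\gamma)-\frac1N\sum_v\E\,\KL(\nu_j^{v,Y}\|\gamma^{v,Y}). \]
The subtracted term must be at most $C_0/K$ for some $j<KN$. We conclude by the inequalities of Pinsker and Jensen.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
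Let $\nu=\nu_j$ be given by Lemma \ref{equil}, and let $Y\sim\nu$. For a probability measure $p$ on $[q]^{B_{R-1}}$, let $\Psi(p)$ be the entropy under $p$ of the label at $e$ given the labels that precede it, averaged over a uniform ordering of $B_{R-1}$. This is a continuous function on a finite-dimensional simplex.

Order $V$ uniformly at random and apply the chain rule to $H(Y)$. In the term of an $R$-regular point $v$, condition also on all labels outside $\Lambda_v$, which can only decrease it. Dropping the other terms gives
\[ H(Y)\ge\sum_{v\text{ $R$-regular}}\E\,\Psi(\nu^{v,Y}). \]
By Lemma \ref{equil} and the uniform continuity of $\Psi$, replacing $\nu^{v,Y}$ by $\gamma^{v,Y}$ changes this sum by at most $N\omega_R(K)$. Here $\omega_R(K)$ does not depend on $n$ and tends to $0$ as $K\to\infty$. For $R$-regular $v$, the number $\Psi(\gamma^{v,Y})$ is a fixed function of the restriction of $Y^v$ to $L_R$. Lemma \ref{stays} thus gives
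\begin{align*}
\liminf_n\frac{H(Y)}N&\ge\E\,\Psi\big(\Prob(\sigma_{B_{R-1}}=\cdot\mid\sigma_{L_R})\big)-\omega_R(K)\\
&=\int_0^1H\big(\sigma_e\mid\tau^t_{\Gamma\setminus e},\sigma_{L_R}\big)\,dt-\omega_R(K).
\end{align*}
For the equality, generate the ordering from the variables $U_g$ and condition on $U_e=t$.

On the other hand, for any $m$ and $\eta$ and all large $n$,
\[ H(Y)\le\log2+\log|\Omega_n(m,\eta)|+\Prob\big(Y\notin\Omega_n(m,\eta)\big)N\log q, \]
and the probability tends to $0$ by Lemma \ref{stays}. So the lower bound above is also a lower bound on $h_\Sigma(\mu)$. Let $K\to\infty$, and then let $R\to\infty$ using monotone convergence.
\end{proof}

\subsection{Completing the Proof}
\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{exists} provides an approximation with $h_\Sigma(\mu)\ne-\infty$. For any such approximation, Lemmas \ref{lower} and \ref{upper} give
\[ \int_0^1\psi(t)\,dt\le h_\Sigma(\mu)\le\hR(\mu)\le\int_0^1\tilde\psi(t)\,dt. \]
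The chain is robust by Proposition \ref{lowtemp} or Proposition \ref{ising}. The two integrals are therefore equal by Lemma \ref{consequences}(a), and Proposition \ref{integral} gives their value.
\end{proof}

\begin{rem}
The proof applies to every robust chain. The product of two robust chains is robust, because its posterior vectors are tensor products. So \eqref{formula} also shows that Rokhlin entropy is additive for products of the chains in Theorem \ref{main}.
\end{rem}

\subsection{On Other Groups}
Let $G$ be an infinite group generated by $s_1,\dots,s_r$. We regard a process on $G$ as a process on $\Gamma$ that is constant on the fibers of $\Gamma\to G$. For an action of $\Gamma$ on $V_n$, call $v$ $\rho$-regular if, for $g,h\in B_{\rho+1}$, we have $vg=vh$ exactly when $g=h$ in $G$. A sofic approximation to $G$ is a sequence of actions in which the fraction of $\rho$-regular points tends to $1$ for each $\rho$.

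The proof of Lemma \ref{lower} used only ergodicity and the fact that $\mu$ and $\gamma$ have the same conditional laws on regular balls. With balls and spheres taken in $G$, it therefore holds for any ergodic Gibbs measure of a nearest-neighbor interaction with positive weights.

\begin{prop}
Let $G$ be non-amenable and sofic. Let $\mu^+$ be the plus state of the Ising model with weights $\exp(J\sigma_g\sigma_{gs_i})$. If $J$ is large enough, then $h_\Sigma(\mu^+)=\hR(\mu^+)$ for every sofic approximation $\Sigma$ to $G$.
\end{prop}
\begin{proof}
The plus state is a factor of an i.i.d.\ process \cite{HJL}. It is therefore ergodic and has good models for every $\Sigma$ \cite{BowenSurvey}. It is essentially free, because each value of a label has probability bounded below given all other labels. By Lemmas \ref{lower} and \ref{upper}, it suffices to show that $\psi=\tilde\psi$. Let $\sigma,\sigma'$ be conditionally independent samples given $\tau^t_{G\setminus e}$. By the exchange in Lemma \ref{swap}, applied on $G$ to the label at $e$, it is enough that the probability of a disagreement path from $e$ to $L_R$ tends to zero.

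By non-amenability, there is $\iota>0$ such that every finite set $F$ has at least $\iota|F|$ boundary edges. Work in finite volume with plus boundary. If all labels in a set $A$ are $-1$, let $F$ be the union of the minus clusters meeting $A$. Exploring from $A$ shows that there are at most $4^{rk}$ possible sets $F$ of size $k$, and flipping $F$ shows that each has probability at most $e^{-2J\iota k}$. So when $\eta=4^re^{-2J\iota}\le1/2$, passing to the limit gives $\mu^+(\sigma_A\equiv-1)\le2\eta^{|A|}$.

On a self-avoiding disagreement path with $R$ vertices, one of $\sigma,\sigma'$ equals $-1$ at least $R/2$ times. Both have law $\mu^+$. Hence such a path from $e$ exists with probability at most $4(2r)^R2^R\eta^{R/2}$, which tends to zero when $J$ is large.
\end{proof}

\section{The Zero Entropy Factor}\label{secPinsker}
It remains to prove Theorem \ref{pinsker}. One direction uses resampling to show that an event outside the tail cannot be encoded cheaply. The other returns to the comparison of noisy and exact leaves, which shows that the tail can be recovered from an arbitrarily sparse sample of itself.

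\subsection{Events Outside the Tail}
\begin{prop}\label{positive}
Let $\mu$ be a Markov chain and let $A$ be an event that is not in $\T$. There is $c>0$ such that $H(\beta)\ge c$ for every countable partition $\beta$ whose translates generate a $\sigma$-algebra containing $A$.
\end{prop}
\begin{proof}
Let $f=\mathbf 1_A$. Since $A\notin\T$, there is $R$ such that $\kappa=\E\operatorname{Var}(f\mid\sigma_{\Gamma\setminus B_{R-1}})>0$. Call $g$ a center if $U_g$ is the smallest value of $U$ on $gB_{2R}$. The balls of radius $R-1$ about the centers are disjoint and non-adjacent. Resample all of them, twice independently, to obtain labelings $\sigma^1$ and $\sigma^2$, each with law $\mu$. When $e$ is a center, every label that was kept lies outside $B_{R-1}$. Conditioning on less can only increase the expected variance, so
\[ \Prob\big(f(\sigma^1)\ne f(\sigma^2)\big)\ge2\kappa/|B_{2R}|=:20a. \]
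Choose a $\{0,1\}$-valued function $f_0$ of the labels on some ball $B_m$, with $\mu(f\ne f_0)\le a$. We claim that $c=32a^2/|B_{R+m}|^2$ has the stated property.

Take the approximation and the labelings $x$ from Lemma \ref{exists}. Choose centers in $V$ by the same rule, and update $x$ at all of them, twice independently, to obtain $Y^1$ and $Y^2$. The rule has bounded range, so the law of $(Y^1,Y^2)$ seen from a uniform point converges to that of $(\sigma^1,\sigma^2)$. In particular, $P_{Y^1}\to\mu$ in probability by Lemma \ref{ergodic}. Write $F(y)=(f_0(y^v))_{v\in V}$, and let $\operatorname{dist}$ be Hamming distance divided by $N=|V|$. For large $n$ we have $\E\operatorname{dist}(F(Y^1),F(Y^2))\ge17a$. The conditional expectation given the centers is then at least $16a$ with probability at least $a$. So we may fix the centers, for each large $n$, in such a way that this expectation is at least $16a$ and $P_{Y^1}\to\mu$ still holds in probability.

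By the triangle inequality, $\E\operatorname{dist}(F(Y^1),z)\ge8a$ for every $z\in\{0,1\}^V$. There are at most $N$ updates, they are independent, and each affects at most $|B_{R+m}|$ coordinates of $F(Y^1)$. McDiarmid's inequality gives
\begin{equation}\label{smallball}
\Prob\big(\operatorname{dist}(F(Y^1),z)\le4a\big)\le e^{-cN}\qquad\text{for all }z\in\{0,1\}^V.
\end{equation}

Suppose now that $\beta$ is as in the statement and $H(\beta)<c$. Outside a set of measure less than $a$, the function $f$ agrees with a $\{0,1\}$-valued function of finitely many translates of a finite coarsening of $\beta$. Approximate that coarsening by a finite partition $\beta_0$ which depends on finitely many labels. If the approximation is close enough, then $H(\beta_0)<c$, and $f_0$ agrees with a function of finitely many translates of $\beta_0$ outside a set of measure less than $3a$.

Let $y$ be any labeling with $P_y$ close enough to $\mu$. Then $F(y)$ is within distance $4a$ of a vector determined by $(\beta_0(y^v))_{v\in V}$. The empirical distribution of the latter is close to the law of $\beta_0$, so it takes at most $e^{c'N}$ values, for some $c'<c$. Summing \eqref{smallball} over these values gives $1-o(1)\le e^{(c'-c)N}$, a contradiction.
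\end{proof}

\subsection{Recovering the Tail from Noisy Leaves}
\begin{prop}\label{zero}
For the Ising chain, the factor defined by $\T$ has Rokhlin entropy zero.
\end{prop}
\begin{proof}
We may assume that $\T$ is nontrivial. For $g\in\Gamma$ and $s\in S$, define
\[ m_{g,s}=\lim_{R\to\infty}\E\big[\sigma_{gs}\mid\sigma_{g(T_s\cap L_R)}\big],\qquad \xi_g=(\operatorname{sign}m_{g,s})_{s\in S}\in\{-1,0,1\}^S. \]
The limits exist by backward martingale convergence, and they are $\T$-measurable. By Bayes' rule, the conditional law of $\sigma_{B_\rho}$ given $\T$ is a function of the $m_{g,s}$ with $g\in L_\rho$. The indicator of a tail event is an $L^1$ limit of conditional expectations of local functions given $\T$. Hence the $m_{g,s}$ generate $\T$. They all have the same law, so $\E|m_{e,s}|>0$.

Fix $t\in(0,1]$ and $s\in S$. For each $g\in T_s\cap L_R$ choose one child $gs'$. Observe $\operatorname{sign}m_{g,s'}$ if $U_g<t$, and observe $*$ otherwise. Given the labels on $B_R$, these observations are independent outputs of a single symmetric channel applied to the labels $\sigma_g$. This channel does not depend on $R$, and it is nontrivial because
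\[ \E[\sigma_g\operatorname{sign}m_{g,s'}]=\lambda\,\E|m_{g,s'}|\ne0. \]
Let $\tilde m^{(R)}$ be the conditional mean of $\sigma_s$ given these observations, and let $m^{(R)}=\E[\sigma_s\mid\sigma_{T_s\cap L_R}]$. Then $\tilde m^{(R)}$ is a conditional expectation of $m^{(R)}$. Applying Theorem \ref{YP} with no observations above the last level gives
\[ \E\big(m^{(R)}-\tilde m^{(R)}\big)^2=\E\big(m^{(R)}\big)^2-\E\big(\tilde m^{(R)}\big)^2\longrightarrow0. \]
Thus $\tilde m^{(R)}\to m_{e,s}$ in $L^2$. In other words, $m_{e,s}$ is a function of the revealed values $\xi_g$, those with $g\ne e$ and $U_g<t$.

Taking $t=1$ and shifting, we see that the process $\xi$ generates $\T$. It is therefore a copy of the tail factor with finitely many labels, and it is ergodic and essentially free. For every $t>0$, the label $\xi_e$ is determined by the noisy version of $\xi$ on $\Gamma\setminus e$. So the function $\tilde\psi$ of the process $\xi$ vanishes on $(0,1]$, and Lemma \ref{upper} shows that its Rokhlin entropy is zero.
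\end{proof}

\begin{proof}[Proof of Theorem \ref{pinsker}]
The tail factor has entropy zero by Proposition \ref{zero}. Any factor of entropy zero has generating partitions of arbitrarily small Shannon entropy, so by Proposition \ref{positive} all of its events lie in $\T$. Finally, $\T$ is trivial exactly when $\lambda^2d\le1$.
\end{proof}

\end{document}
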